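\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,mathtools,bm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\renewcommand\P{\mathbb{P}}
\newcommand\E{\mathbb{E}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\A{\mathbb{A}}
\newcommand\T{\mathbb{T}}
\newcommand\Q{\mathbb{Q}}
\newcommand\C{\mathbb{C}}
\newcommand\Sample{\mathcal{S}}
\newcommand\Op{\operatorname{T}}
\newcommand\eps{\varepsilon}
\renewcommand\Re{\operatorname{Re}}

\begin{document}

\title[Ionescu--Wainger theory without loss]{Major arc sampling and the Ionescu--Wainger theorem without loss}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B15, 11P55, 60E15}

\begin{abstract}
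We prove that a function on $\Z^d$ with spectrum on the classical major arcs, with denominators up to $N$ and width $\exp(-\log^C N)$, has asymptotically the same $\ell^p$ norm as its adelic counterpart, for every $0<p<\infty$. Tao's sampling theorem gave comparability, for $1<p<\infty$ and width $\exp(-N^\rho)$. It follows that linear, multilinear and maximal major arc multipliers have asymptotically the same norms on the integers and on the adeles. As an application we find the threshold for an Ionescu--Wainger theorem with bounded constant: to cover all denominators up to $N$ in $\ell^p$, it is necessary and sufficient to allow denominators up to $\exp((\log N)^{\kappa_p+o(1)})$, where $\kappa_p=\frac{\pi+2\arcsin|1-2/p|}{\pi-2\arcsin|1-2/p|}$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the passage between major arc analysis on $\Z^d$ and low frequency analysis on the adelic integers $\A_\Z^d=\R^d\times\hat\Z^d$. We first fix the objects to be compared, following the conventions of \cite{tao}.

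\begin{definition}[Band-limited functions and sampling]
We give $\A_\Z^d$ the product of Lebesgue measure and Haar probability measure; its dual group is $\R^d\times(\Q/\Z)^d$. For $\alpha\in(\Q/\Z)^d$ let $q(\alpha)$ be the least common denominator of the coordinates of $\alpha$. For $N\geq 2$ and $\eps>0$ put
$$\Sigma_N\coloneqq\{\alpha: q(\alpha)\leq N\},\qquad \Omega_{N,\eps}\coloneqq[-\eps,\eps]^d\times\Sigma_N.$$
A function $F$ from $\A_\Z^d$ to a finite-dimensional Hilbert space $H$ is \emph{$(N,\eps)$-band-limited} if
\begin{equation}\label{band}
F(x,y)=\sum_{\alpha\in\Sigma_N}F_\alpha(x)e(-y\cdot\alpha),
\end{equation}
where each $F_\alpha$ is bounded and continuous, with distributional Fourier transform supported in $[-\eps,\eps]^d$. Its \emph{sample} is $\Sample F\coloneqq F\circ\iota$, where $\iota\colon\Z^d\to\A_\Z^d$ is the diagonal embedding.
\end{definition}

The spectrum of $\Sample F$ lies in the classical major arcs $\Sigma_N+[-\eps,\eps]^d\subset\T^d$. When these arcs are disjoint, sampling is an isometry in $L^2$. To move estimates from the adeles, where the real and arithmetic variables separate, to the integers, one needs a similar statement in $L^p$.

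For exponentially narrow arcs, $\eps\leq e^{-CN}$, this follows from the sampling principle of Magyar, Stein and Wainger \cite{msw}; see \cite[Theorem 4.18]{kmt}. For wider arcs the available results rest on the multiplier theorem of Ionescu and Wainger \cite{iw}. Tao \cite{tao} proved that theorem with a constant independent of $N$. He also showed that $\|\Sample F\|_{\ell^p}$ and $\|F\|_{L^p}$ are comparable when $1<p<\infty$ and $\eps\leq\exp(-N^\rho)$, with constants that blow up as $\rho\to0$ and at the endpoints in $p$. His multiplier theorem requires enlarging $\Sigma_N$ to a set with denominators as large as $\exp(N^\rho)$.

More recently, Kosz, Mirek, Peluse, Wan and Wright \cite{kmpww} proved an Ionescu--Wainger theorem for $\Sigma_N$ itself, on arcs of polynomial width, with a loss of $N^{o(1)}$. Kosz, Mirek, S{\l}omian and Zhang \cite{kmsz} reduced the loss to $N^{C_p/\log\log N}$ and showed that some loss is unavoidable for $p\neq2$. S{\l}omian \cite{slomian} then showed that their upper bound is sharp. Thus one has had to choose between very large denominators and a loss that is almost a power of $N$. Both theories proceed through a Fourier projection onto the arcs, and so neither reaches $p\leq1$.

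Our main result is that sampling involves no loss at all.

\begin{theorem}[Lossless major arc sampling]\label{main}
There is an absolute constant $C_0$ with the following property. Let $L\geq2$ and $0<p<\infty$, and suppose that
$$d,\ p,\ 1/p,\ \log N,\ \log M\ \leq L,\qquad \eps\leq\exp(-L^{C_0}).$$
Then for any $(N,\eps)$-band-limited functions $F_1,\dots,F_M\colon\A_\Z^d\to H$ one has
$$e^{-1/L}\Big\|\max_j\|F_j\|_H\Big\|_{L^p(\A_\Z^d)}\leq\Big\|\max_j\|\Sample F_j\|_H\Big\|_{\ell^p(\Z^d)}\leq e^{1/L}\Big\|\max_j\|F_j\|_H\Big\|_{L^p(\A_\Z^d)},$$
where the norms are allowed to be infinite.
\end{theorem}

The basic case is $M=1$ and $L=\log N$, with $d,p$ fixed and $N$ large. It reads
$$\|\Sample F\|_{\ell^p(\Z^d;H)}=\Big(1+O\Big(\frac1{\log N}\Big)\Big)\|F\|_{L^p(\A_\Z^d;H)}\quad\text{when }\eps\leq\exp(-\log^{C_0}N).$$
Any norm on $\C^J$ is within a factor $e^{1/L}$ of a maximum of $\exp(O(J\log L))$ absolute values of linear functionals. So, after enlarging $C_0$, the theorem also covers every normed space of dimension at most $L$, such as a variation norm over $L$ indices.

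We have not tried to optimize $C_0$, and we do not know whether polynomial width is enough for all $p\geq1$. For $p<1$ it is not, so the quasi-polynomial form of the hypothesis cannot be avoided.

\begin{proposition}[Polynomial width does not suffice]\label{width}
Let $d=1$, $0<p<1$, $1<\beta<\frac{2}{1+p}$ and $\eps=\exp(-\log^\beta N)$. There is $c>0$ such that for all large $N$ some $(N,\eps)$-band-limited $F$ satisfies $0<\|F\|_{L^p}<\infty$ and $\|\Sample F\|_{\ell^p}\geq\exp(\log^cN)\|F\|_{L^p}$.
\end{proposition}

We turn to multipliers. Let $r\geq1$, let $m$ be a smooth symbol on $(\R^d\times(\Q/\Z)^d)^r$ supported in $\Omega_{N,\eps}^r$, and let $\check m$ be its inverse Fourier transform. It defines an $r$-linear operator on each of the two groups:
\begin{align*}
\Op_m(F_1,\dots,F_r)(z)&\coloneqq\int_{(\A_\Z^d)^r}\check m(z-z_1,\dots,z-z_r)\prod_{i=1}^rF_i(z_i)\,dz_i,\\
\Op^\Z_m(f_1,\dots,f_r)(n)&\coloneqq\sum_{n_1,\dots,n_r\in\Z^d}\check m(\iota(n-n_1),\dots,\iota(n-n_r))\prod_{i=1}^rf_i(n_i).
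\end{align*}
For $r=1$, $\Op_m^\Z$ is the Fourier multiplier with symbol $\sum_\alpha m(\xi-\alpha,\alpha)$.

\begin{theorem}[Lossless multiplier transference]\label{transfer}
There is an absolute constant $C_1$ with the following property. Let $L\geq2$, $1<p_1,\dots,p_r\leq\infty$ and $0<p<\infty$, and suppose that
$$d,\ r,\ p,\ 1/p,\ p_1',\dots,p_r',\ \log N,\ \log M\ \leq L,\qquad\eps\leq\exp(-L^{C_1}).$$
Let $m_1,\dots,m_M$ be smooth symbols supported in $\Omega_{N,\eps}^r$. Then the norms of
$$\max_j|\Op^\Z_{m_j}|\colon\ell^{p_1}\times\dots\times\ell^{p_r}\to\ell^p\qquad\text{and}\qquad\max_j|\Op_{m_j}|\colon L^{p_1}\times\dots\times L^{p_r}\to L^p$$
differ by a factor of at most $e^{1/L}$.
\end{theorem}

This includes output exponents $p\leq1$, which arise for the bilinear averages of \cite{kmt} and which \cite{tao} notes are beyond its method. The theorem also shows that, at these widths, the loss found in \cite{kmsz,slomian} comes entirely from the sharp cutoff $1_{q(\alpha)\leq N}$ on $\hat\Z^d$. One can therefore hope to remove it by smoothing the cutoff. The next theorem says how much room the smoothing needs. For $1<p<\infty$ put
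$$\phi_p\coloneqq\arcsin\Big|1-\frac2p\Big|,\qquad\kappa_p\coloneqq\frac{\pi+2\phi_p}{\pi-2\phi_p};$$
for instance $\kappa_4=\kappa_{4/3}=2$.

\begin{theorem}[Ionescu--Wainger theorem with optimal denominators]\label{iw}
Fix $d\geq1$, $1<p<\infty$ with $p\neq2$, and $\kappa>1$. Put $\sigma_0\coloneqq\frac{\kappa_p-\kappa}{\kappa_p-1}$. Let $N$ be large, and put $N'\coloneqq\exp(\log^\kappa N)$.
\begin{itemize}
\item[(i)] Fix $0\leq\sigma<1$ with $\sigma>\sigma_0$. There is a weight $w\colon\Z_+\to[0,1]$, equal to $1$ for $q\leq N$ and to $0$ for $q>N'$, with the following property. If $\eps\leq\exp(-\log^{C_1\kappa}N)$ and $m\in C^\infty_c(\R^d)$ is supported in $[-\eps,\eps]^d$, then the multiplier with symbol $\sum_\alpha w(q(\alpha))m(\xi-\alpha)$ has $\ell^p(\Z^d)$ operator norm at most
$$\exp\big(O_{d,p,\kappa,\sigma}(\log^\sigma N)\big)\,\|\Op_m\|_{L^p(\R^d)\to L^p(\R^d)}.$$
In particular, if $\kappa>\kappa_p$ one may take $\sigma=0$, and the constant is independent of $N$.
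\item[(ii)] Suppose that $\kappa<\kappa_p$, and that $\eps\leq(N')^{-C_p}$ for a suitable constant $C_p$. Any smooth symbol on $\T^d$ that equals $1$ on $\Sigma_N$ and vanishes outside $\Sigma_{N'}+[-\eps,\eps]^d$ has $\ell^p(\Z^d)$ operator norm at least
$$\exp\big(c_{p,\kappa}(\log N)^{\sigma_0}/\log\log N\big)$$
for some $c_{p,\kappa}>0$.
\end{itemize}
\end{theorem}

Thus for $1<\kappa<\kappa_p$ the best possible loss is $\exp((\log N)^{\sigma_0+o(1)})$. As $\kappa$ increases, the exponent falls linearly from the value $1$ found in \cite{kmsz,slomian} to zero.

The proof of Theorem \ref{main} uses neither the Ionescu--Wainger theorem nor superorthogonality. It has four steps.
\begin{itemize}
\item[(i)] A trigonometric polynomial with frequencies in $\Sigma_N$ has degree $O(\log N)$ as a function of the residues modulo prime powers. On a long box, these residues are almost $K$-wise independent for a large $K$.
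\item[(ii)] A low degree function $G$ is nearly constant on most small random subcubes, even if the subcubes are weighted by the size of $G$ (Section \ref{rest-sec}).
\item[(iii)] We write $\|G\|^p$ as a superposition of the functions $\|G\|^2/(\|G\|^2+t)$, and bound these from both sides by completing a square. On each subcube we use the best constant in the square. The average of these constants has an exponentially small high degree part, which can be discarded (Section \ref{moment-sec}).
\item[(iv)] We freeze the real variable on each box, and reduce to $M=1$ and $p\leq1$ by taking tensor powers (Section \ref{proof-sec}).
\end{itemize}
Theorem \ref{transfer} then follows from the Hahn--Banach theorem, which takes the place of the Fourier projection. Theorem \ref{iw} is proved in Section \ref{arc-sec}, and Proposition \ref{width} in Appendix \ref{width-sec}.

Several ingredients have precedents. For even integer exponents, the comparison of an interval with a product of cyclic groups is a matter of orthogonality; Green and Sawhney \cite{gs} use it in this form. The distribution of a polynomial under bounded independence was studied in \cite{dkn,kane}, with additive errors, whereas we need relative errors in the moments. Restriction lemmas for polynomials were proved on the cube in \cite{kkl}, with exponential dependence on the degree, and in Gaussian space in \cite{ost,km}. The idea behind Lemma \ref{spectral}, which compares the degree filtration with its image under multiplication by a polynomial, is not ours. Dimension counts of this kind go back to \cite{abfr}, and closely related influence bounds appear in the recent proof of the asymptotic Gotsman--Linial conjecture \cite{openai} and in \cite{greb}. We prove the version that we need.

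\subsection{Notation}
We write $e(\theta)\coloneqq e^{2\pi i\theta}$ and $[n]\coloneqq\{1,\dots,n\}$, and $p'$ is the dual exponent of $p$. Random objects are in boldface, and $\E_Qf$ is the average of $f$ over a finite family $Q$ of points. The letters $C,c$ and the notation $O(\cdot)$ refer to absolute constants unless we say otherwise. Hilbert spaces are complex and finite-dimensional, and we usually drop the subscript from their norms.

We use Nikolskii's inequality in the following form. Let $g$ be a bounded continuous $H$-valued function in $L^p$, where $0<p\leq2$, on $\R^d$ or on a compact abelian group. If its spectrum lies in a set $\Xi$ of finite measure $|\Xi|$, then
\begin{equation}\label{nik}
\|g\|_\infty^p\leq|\Xi|\,\|g\|_p^p.
\end{equation}
Indeed $\|g\|_\infty^2\leq|\Xi|\|g\|_2^2\leq|\Xi|\|g\|_\infty^{2-p}\|g\|_p^p$. We also note that $|\Sigma_N|\leq N^{d+1}$.

\section{Random restrictions}\label{rest-sec}

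In this section $G\colon\{-1,1\}^n\to H$ is a polynomial of degree at most $k$, where $k\geq1$. We write $x^i$ for the point $x$ with its $i^{\rm th}$ coordinate flipped, and $Q(A,x)$ for the subcube of points that agree with $x$ outside $A\subseteq[n]$. For a finite family $Q$ of points put
$$W(Q)\coloneqq\E_Q\|G\|^2,\qquad V(Q)\coloneqq\E_Q\|G-\E_QG\|^2=W(Q)-\|\E_QG\|^2.$$
A \emph{$\delta$-random subcube} is $Q(\mathbf A,\mathbf x)$, where $\mathbf x$ is uniform and $\mathbf A$ contains each index independently with probability $\delta$.

\begin{theorem}[Weighted restriction theorem]\label{rest}
For $k\geq1$ and $0<\gamma\leq1/2$ there is $\delta\geq(\gamma/k)^{C}$, depending only on $k$ and $\gamma$, such that for all $n,H,G$ and all $0\leq s<1$, a $\delta$-random subcube $\mathbf Q$ satisfies
\begin{equation}\label{rest-eq}
\E\,V(\mathbf Q)W(\mathbf Q)^{s-1}\leq\gamma\,\E\,W(\mathbf Q)^s.
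\end{equation}
Here $VW^{s-1}$ is taken to be zero when $W=0$, and $W^0=1$.
\end{theorem}

We first show that the direction of $G$ is stable.

\begin{lemma}[Projective stability]\label{spectral}
Suppose that $G$ does not vanish, and let $u\coloneqq G/\|G\|$. For independent uniform $\mathbf x\in\{-1,1\}^n$ and $\mathbf i\in[n]$,
$$\E\big(1-|\langle u(\mathbf x),u(\mathbf x^{\mathbf i})\rangle|^2\big)\leq4k/\sqrt n.$$
\end{lemma}

\begin{proof}
We may assume $2k\leq\sqrt n$. Consider the self-adjoint operators on scalar functions
$$\mathcal Av(x)\coloneqq\sum_iv(x^i),\qquad\mathcal Bv(x)\coloneqq\sum_i\langle u(x^i),u(x)\rangle v(x^i).$$
The operator $\mathcal A$ multiplies characters of degree $j$ by $n-2j$. Extending it to $H$-valued functions, we have $\langle\mathcal Bv,v\rangle=\langle\mathcal A(uv),uv\rangle$.

Let $v=\|G\|P$, with $P$ a scalar polynomial of degree at most $j$. Then $uv=GP$ has degree at most $j+k$, so $\langle\mathcal Bv,v\rangle\geq(n-2j-2k)\|v\|_2^2$. These $v$ form a space of dimension $\sum_{i\leq j}\binom ni$. By the min-max principle, the eigenvalues in decreasing order satisfy $\lambda_l(\mathcal B)\geq\lambda_l(\mathcal A)-2k$ for all $l$.

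Both operators change sign under conjugation by the parity function, so both spectra are symmetric about zero. Hence $|\lambda_l(\mathcal B)-\lambda_l(\mathcal A)|\leq2k$ for all $l$, and
$$(2^{-n}\operatorname{tr}\mathcal B^2)^{1/2}\geq(2^{-n}\operatorname{tr}\mathcal A^2)^{1/2}-2k=\sqrt n-2k.$$
Since $2^{-n}\operatorname{tr}\mathcal B^2=n\,\E|\langle u(\mathbf x),u(\mathbf x^{\mathbf i})\rangle|^2$, the claim follows.
\end{proof}

This says nothing about scalar functions. We obtain information about $G$ itself by applying it to the restrictions of $G$ to subcubes.

\begin{lemma}[Subcubes of fixed dimension]\label{chain}
Suppose that $G$ does not vanish, and let $1\leq b\leq a\leq n/2$ be integers. Let $\mathbf B$ be a uniform $b$-element subset of $[n]$, and let $\mathbf x$ be uniform and independent of $\mathbf B$. Then
$$\E\,\frac{V(Q(\mathbf B,\mathbf x))}{W(Q(\mathbf B,\mathbf x))}\leq\frac{bk}a+3ak^{1/2}n^{-1/4}.$$
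\end{lemma}

\begin{proof}
Order the coordinates at random as $\mathbf i_1,\dots,\mathbf i_n$. Put $\mathbf B_j\coloneqq\{\mathbf i_1,\dots,\mathbf i_j\}$ and $\mathbf Q_j\coloneqq Q(\mathbf B_j,\mathbf x)$, and take $\mathbf B=\mathbf B_b$. Let $\Pi$ be the orthogonal projection that subtracts from a function its average over the coordinates in $\mathbf B$. For $b\leq j\leq a$ put
$$\mathbf v_j\coloneqq\frac{\E_{\mathbf Q_j}\|\Pi G\|^2}{\E_{\mathbf Q_j}\|G\|^2}.$$
We have to bound $\E\mathbf v_b$. Given $\mathbf Q_a$, the set $\mathbf B$ is a uniform $b$-element subset of $\mathbf B_a$. It meets a given set of size at most $k$ with probability at most $bk/a$. Parseval's identity on $\mathbf Q_a$ therefore gives $\E\mathbf v_a\leq bk/a$.

Now let $b\leq j<a$, and condition on $\mathbf i_1,\dots,\mathbf i_j$. View $G$ as a non-vanishing polynomial of degree at most $k$ in the other $n-j\geq n/2$ variables, with values in the Hilbert space $L^2(\{-1,1\}^{\mathbf B_j};H)$. Let $\mathbf u$ and $\mathbf u'$ be its normalized values at $\mathbf x$ and $\mathbf x^{\mathbf i_{j+1}}$. Then $\mathbf v_j=\langle\Pi\mathbf u,\mathbf u\rangle$, while $\mathbf v_{j+1}$ is a convex combination of $\langle\Pi\mathbf u,\mathbf u\rangle$ and $\langle\Pi\mathbf u',\mathbf u'\rangle$.

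The difference of the rank one projections onto $\mathbf u$ and $\mathbf u'$ has rank at most two, with eigenvalues $\pm(1-|\langle\mathbf u,\mathbf u'\rangle|^2)^{1/2}$. Hence $|\mathbf v_{j+1}-\mathbf v_j|\leq(1-|\langle\mathbf u,\mathbf u'\rangle|^2)^{1/2}$. By Lemma \ref{spectral} and Cauchy--Schwarz, the expectation of this is at most $3k^{1/2}n^{-1/4}$. Summing over $j$ completes the proof.
\end{proof}

We shall use two standard consequences of hypercontractivity \cite[Chapter 9]{odonnell}. If $f$ is a real function on the cube, with degree $j$ component $f_j$, then $\sum_jk^{-j}\|f_j\|_2^2\leq\|f\|_{1+1/k}^2$. Also $\|G\|_t^2\leq(t-1)^k\|G\|_2^2$ for $t\geq2$; the $H$-valued case follows from the scalar one by Minkowski's inequality. Taking $t=2+2/k$, we conclude that
\begin{equation}\label{hyper}
\sum_jk^{-j}\|f_j\|_2^2\leq e^4\|G\|_2^4\qquad\text{for }f(x)\coloneqq\|G(x)\|^2.
\end{equation}

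\begin{proof}[Proof of Theorem \ref{rest}]
We begin with $s=0$. Replacing $G$ by $(G,\tau)\in H\oplus\C$ and letting $\tau\to0$, we may assume that $G$ does not vanish. For a large absolute constant $C$, put
$$b\coloneqq\lceil Ck^3\gamma^{-4}\rceil,\qquad a\coloneqq\lceil3bk/\gamma\rceil,\qquad D\coloneqq\lceil(9a/\gamma)^4k^2\rceil,\qquad\delta\coloneqq b/D.$$
Take a uniform map $\mathbf h\colon[n]\to[D]$ and an independent uniform $\mathbf x$. For $z\in\{-1,1\}^D$ let $\mathbf x(z)$ be the point with coordinates $\mathbf x_iz_{\mathbf h(i)}$. Then $\mathbf Q\coloneqq Q(\mathbf h^{-1}([b]),\mathbf x)$ is a $\delta$-random subcube. It contains the family $\mathbf Q'$ of the $2^b$ points $\mathbf x(z)$ with $z_{b+1}=\dots=z_D=1$.

The function $z\mapsto G(\mathbf x(z))$ has degree at most $k$, and its law is invariant under permutations and sign changes of the $z_j$. Lemma \ref{chain} thus gives
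\begin{equation}\label{hash}
\E\,V(\mathbf Q')/W(\mathbf Q')\leq2\gamma/3.
\end{equation}

To pass from $\mathbf Q'$ to $\mathbf Q$, condition on $\mathbf Q$ and normalize $W(\mathbf Q)=1$. Let $f=\sum_S\hat f(S)\chi_S$ be a scalar or $H$-valued polynomial of degree at most $2k$ on $\mathbf Q$. The average of $\chi_S$ over $\mathbf Q'$ is $\chi_S(\mathbf x)$ if $\mathbf h$ takes each value an even number of times on $S$, and is zero otherwise. By a union bound over the pairings of $S$, the first event has probability at most $(|S|/b)^{|S|/2}\leq\theta^{|S|}$, where $\theta\coloneqq(2k/b)^{1/2}\leq1/k$. Therefore
$$\E\|\E_{\mathbf Q'}f-\E_{\mathbf Q}f\|^2\leq\sum_{S\neq\emptyset}\theta^{|S|}\|\hat f(S)\|^2.$$
We apply this to $f=G$, and to $f=\|G\|^2$ using \eqref{hyper}. This gives
$$\E\|\E_{\mathbf Q'}G-\E_{\mathbf Q}G\|^2\leq\theta,\qquad\E|W(\mathbf Q')-1|^2\leq e^4k\theta.$$
The numbers $t\coloneqq\|\E_{\mathbf Q}G\|$ and $t'\coloneqq\|\E_{\mathbf Q'}G\|/W(\mathbf Q')^{1/2}$ lie in $[0,1]$, and
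$$|t-t'|\leq\|\E_{\mathbf Q'}G-\E_{\mathbf Q}G\|+|W(\mathbf Q')-1|.$$
So $\E|t^2-(t')^2|\leq17(k\theta)^{1/2}\leq\gamma/3$. The ratio $V/W$ equals $1-t^2$ on $\mathbf Q$ and $1-(t')^2$ on $\mathbf Q'$. Together with \eqref{hash}, this proves \eqref{rest-eq} for $s=0$.

Now let $0<s<1$; we may assume that $G$ is not identically zero. We introduce the weight by means of the series representation of stable laws \cite{lwz}. Let $\bm\lambda_1>\bm\lambda_2>\dots$ be the points of a Poisson process on $(0,\infty)$ with intensity $\lambda^{-1-s}\,d\lambda$. Their sum is almost surely finite. Let $\mathbf Q_1,\mathbf Q_2,\dots$ be independent copies of $\mathbf Q$, independent of this process. Then $\mathbf Z\coloneqq\sum_i\bm\lambda_iW(\mathbf Q_i)$ is almost surely finite and positive.

Apply the case $s=0$ to the $H^J$-valued polynomial
$$(x^{(1)},\dots,x^{(J)})\mapsto\big(\bm\lambda_i^{1/2}G(x^{(i)})\big)_{i\leq J}$$
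in $nJ$ variables, which still has degree at most $k$. Letting $J\to\infty$, we obtain
$$\E\,\mathbf Z^{-1}\sum_i\bm\lambda_iV(\mathbf Q_i)\leq\gamma.$$
On the other hand, for $U=V$ or $U=W$, Mecke's formula \cite[Theorem 4.1]{lp} gives
$$\E\,\mathbf Z^{-1}\sum_i\bm\lambda_iU(\mathbf Q_i)=\E\int_0^\infty\frac{\lambda U(\mathbf Q)}{\lambda W(\mathbf Q)+\mathbf Z}\,\frac{d\lambda}{\lambda^{1+s}}=\frac{\pi\,\E\mathbf Z^{-s}}{\sin\pi s}\,\E\,U(\mathbf Q)W(\mathbf Q)^{s-1},$$
where $\mathbf Q$ is independent of $\mathbf Z$. For $U=W$ the left-hand side equals $1$. Dividing the two identities gives \eqref{rest-eq}.
\end{proof}

\section{Moment comparison}\label{moment-sec}

Let $X=X_1\times\dots\times X_n$ be a product of finite sets, with uniform probability measure $\mu$. A function on $X$ has \emph{degree at most $k$} if it is a sum of functions each depending on at most $k$ coordinates. A probability measure $\nu$ on $X$ is \emph{$K$-wise independent} if $\int P\,d\nu=\int P\,d\mu$ for every $P$ of degree at most $K$.

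\begin{theorem}[Moments under bounded independence]\label{moment}
Let $k\geq1$, $0<p\leq1$, $0<\gamma\leq1/2$ and $R\geq2$. Let $G\colon X\to H$ have degree at most $k$ and satisfy $\|G\|_\infty\leq R\|G\|_{L^p(\mu)}$. If $\nu$ is $K$-wise independent with $K\geq(k/\gamma)^{C}p^{-1}\log R$, for a sufficiently large $C$, then
$$\int\|G\|^p\,d\nu=(1+O(\gamma))\int\|G\|^p\,d\mu.$$
\end{theorem}

\begin{proof}
Normalize $\|G\|_{L^p(\mu)}=1$, put $s\coloneqq p/2$, and take $\delta$ from Theorem \ref{rest}. Let $\mathbf x^{1}$ and $\mathbf x^{-1}$ be independent samples from $\mu$. For $z\in\{-1,1\}^n$ let $\mathbf x^z$ be the point with coordinates $\mathbf x_i^{z_i}$. Let $\mathbf Q$ be the family of points $\mathbf x^z$, as $z$ ranges over an independent $\delta$-random subcube. The function $z\mapsto G(\mathbf x^z)$ has degree at most $k$. Writing $\mathbf V=V(\mathbf Q)$ and $\mathbf W=W(\mathbf Q)$, we apply Theorem \ref{rest} conditionally on $\mathbf x^{\pm1}$ and average, to get
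\begin{equation}\label{weighted}
\E\,\mathbf V\mathbf W^{s-1}\leq\gamma\,\E\,\mathbf W^s.
\end{equation}

Define an operator $T$ from $L^2(\mu)$ to square-integrable random variables by $Tf\coloneqq\E_{\mathbf Q}f$. A uniform point $\mathbf y$ of $\mathbf Q$ has law $\mu$, so the adjoint is a conditional expectation: $T^*\mathbf c(y)=\E(\mathbf c\mid\mathbf y=y)$. A second uniform point of $\mathbf Q$ is obtained from $\mathbf y$ by resampling each coordinate independently with probability $\delta/2$. Hence $T^*T$ multiplies the degree $j$ part of the orthogonal (Hoeffding) decomposition of $L^2(\mu)$ by $(1-\delta/2)^j$. If $\Pi_J$ is the orthogonal projection onto functions of degree at most $J$, it follows that
\begin{equation}\label{tail}
\|(1-\Pi_J)T^*\|=\|T(1-\Pi_J)\|\leq e^{-\delta J/4}.
\end{equation}
We take $J\coloneqq\lfloor K/2\rfloor-k$.

Fix $t>0$ and put $h\coloneqq\|G\|^2+t$. Let $g$ be either $G$ or the constant $t^{1/2}$. We claim that
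\begin{equation}\label{square}
\int\frac{\|g\|^2}h\,d\nu\geq\E\,\frac{\|Tg\|^2}{Th}-E_t,\qquad\text{where }E_t\coloneqq4e^{-\delta J/4}\Big(1+\frac{R^2}t\Big).
\end{equation}
To see this, put $\mathbf c\coloneqq Tg/Th$, $u\coloneqq T^*\mathbf c$ and $\tilde u\coloneqq\Pi_Ju$. Since $\|Tg\|^2\leq Th$ and $Th\geq t$, we have $\|\mathbf c\|\leq t^{-1/2}$. Define
$$\mathcal E(v)\coloneqq\int\big(2\Re\langle g,v\rangle-h\|v\|^2\big)\,d\mu.$$
Completing the square gives $\|g\|^2/h\geq2\Re\langle g,\tilde u\rangle-h\|\tilde u\|^2$ pointwise. The right-hand side has degree at most $2k+2J\leq K$, so the left-hand side of \eqref{square} is at least $\mathcal E(\tilde u)$.

By \eqref{tail} we have $\|u-\tilde u\|_2\leq e^{-\delta J/4}t^{-1/2}$. Also $\|\tilde u\|_2\leq\|u\|_2\leq t^{-1/2}$ and $\|g\|^2\leq h\leq R^2+t$. These bounds give $|\mathcal E(u)-\mathcal E(\tilde u)|\leq E_t$. Finally, Jensen's inequality gives $\|u\|^2\leq T^*(\|\mathbf c\|^2)$, whence
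$$\mathcal E(u)\geq\E\big(2\Re\langle Tg,\mathbf c\rangle-\|\mathbf c\|^2\,Th\big)=\E\,\frac{\|Tg\|^2}{Th}.$$
This proves \eqref{square}.

The two choices of $g$ give functions $\|g\|^2/h$ that add up to $1$. The two lower bounds therefore combine into
\begin{equation}\label{sandwich}
\E\,\frac{\mathbf W-\mathbf V}{\mathbf W+t}-E_t\leq\int\frac{\|G\|^2}{\|G\|^2+t}\,d\nu\leq\E\,\frac{\mathbf W}{\mathbf W+t}+E_t.
\end{equation}

For $a\geq0$ we have
$$a^s=c_s\int_0^\infty\frac a{a+t}\,t^{s-1}\,dt,\qquad c_s\coloneqq\frac{\sin\pi s}\pi\leq s.$$
If $a\leq R^2$, then the ranges $t<t_0\coloneqq\gamma^{1/s}$ and $t>t_1\coloneqq R^4/\gamma^2$ each contribute at most $\gamma$. Moreover
$$c_s\int_{t_0}^{t_1}E_t\,t^{s-1}\,dt\leq4e^{-\delta J/4}(1+R^2/t_0)\,t_1^s\leq\gamma$$
by the hypothesis on $K$. Integrating \eqref{sandwich} over $[t_0,t_1]$ and using \eqref{weighted}, we obtain
$$(1-\gamma)\,\E\mathbf W^s-3\gamma\leq\int\|G\|^p\,d\nu\leq\E\mathbf W^s+3\gamma.$$
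This holds in particular for $\nu=\mu$, which shows that $\E\mathbf W^s=1+O(\gamma)$. The theorem follows.
\end{proof}

\section{Proof of the sampling and transference theorems}\label{proof-sec}

We start with a local statement, which may be regarded as an $L^p$ form of the large sieve.

\begin{proposition}[Sampling on a box]\label{box}
Let $L\geq2$ and $0<p\leq1$, with $d,1/p,\log N\leq L$. Let $P\colon\hat\Z^d\to H$ have spectrum in $\Sigma_N$. Let $I\subset\Z^d$ be a product of $d$ intervals of $\Lambda$ integers each, where $\Lambda\geq\exp(L^C)$ for a sufficiently large $C$. Then
$$\E_I\|P\|^p=(1+O(1/L))\int_{\hat\Z^d}\|P\|^p.$$
\end{proposition}

\begin{proof}
For each prime $\ell\leq N$ let $q_\ell$ be the largest power of $\ell$ not exceeding $N$, and put $X\coloneqq\prod_\ell(\Z/q_\ell\Z)^d$, with one coordinate for each prime. Then $P$ descends to a function on $X$ of degree at most $\log_2N$. By \eqref{nik},
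\begin{equation}\label{sup}
\|P\|_\infty^p\leq N^{d+1}\|P\|_p^p.
\end{equation}
So Theorem \ref{moment} applies with $\gamma=1/L$ and some integer $K=L^{O(1)}$.

Let $g$ be the density, with respect to $\mu$, of the image in $X$ of the uniform measure on $I$. A non-trivial character of degree at most $K$ has denominator at most $N^K$. There are thus at most $N^{K(d+1)}$ such characters, and each has average at most $N^K/\Lambda$ in absolute value on $I$. Let $g_0$ be the part of the Fourier expansion of $g$ coming from these characters. It is real, and $\|g_0\|_\infty\leq\theta\coloneqq N^{K(d+2)}/\Lambda$.

We now correct $g$, in the spirit of \cite{agm}. The function
$$g'\coloneqq\frac{g-g_0+\theta}{1+\theta}$$
is the density of a $K$-wise independent probability measure, and $\|g-g'\|_{L^1(\mu)}\leq3\theta$. Apply Theorem \ref{moment} to $g'\,d\mu$. By \eqref{sup}, replacing $g'$ by $g$ changes the integral of $\|P\|^p$ by at most $3\theta N^{d+1}\|P\|_p^p$. This is $O(\|P\|_p^p/L)$ if $C$ is large enough.
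\end{proof}

For $0<p<\infty$ put $b\coloneqq\lceil2/p\rceil$ and
\begin{equation}\label{psi}
\psi(x)\coloneqq\prod_{j=1}^d\Big(\frac{\sin(\pi x_j/b)}{\pi x_j/b}\Big)^b.
\end{equation}
This function has spectrum in $[-\frac12,\frac12]^d$ and satisfies $\psi(0)=1$, $|\psi|\leq1$ and $\int|\psi|^p\leq b^d$. By Bernstein's inequality, $|1-\psi(x)|\leq\pi d|x|_\infty$.

\begin{proposition}[Sampling for small exponents]\label{small}
Let $L\geq2$ and $0<p\leq1$, with $d,1/p,\log N\leq L$, and let $\eps\leq\exp(-L^C)$ for a sufficiently large $C$. If $F\in L^p(\A_\Z^d;H)$ is $(N,\eps)$-band-limited, then
$$\sum_{n\in\Z^d}\|\Sample F(n)\|^p=(1+O(1/L))\int_{\A_\Z^d}\|F\|^p.$$
\end{proposition}

\begin{proof}
Take an integer $\Lambda=\exp(L^{O(1)})$ for which Proposition \ref{box} applies. We may assume that $\pi d\eps\Lambda\leq1/2$. For $x\in\R^d$ put $I_x\coloneqq\Z^d\cap(x+[0,\Lambda)^d)$. By Fubini's theorem and Proposition \ref{box} respectively,
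\begin{align*}
\int_{\R^d}\E_{n\in I_x}\|F(n,n)\|^p\,dx&=\sum_n\|\Sample F(n)\|^p,\\
\int_{\R^d}\E_{n\in I_x}\|F(x,n)\|^p\,dx&=(1+O(1/L))\int_{\A_\Z^d}\|F\|^p.
\end{align*}
Expand $F$ as in \eqref{band}. Since $p\leq1$, the two left-hand sides differ by at most
\begin{equation}\label{freeze}
\sum_{\alpha\in\Sigma_N}\int_{\R^d}\sup_{|v|_\infty\leq\Lambda}\|F_\alpha(x+v)-F_\alpha(x)\|^p\,dx.
\end{equation}

Fix $\alpha$ and $x$, and put $g(v)\coloneqq F_\alpha(x+v)\psi(\eps v)$. This function has spectrum in $[-2\eps,2\eps]^d$. For $|v|_\infty\leq\Lambda$, Bernstein's inequality gives $\|g(v)-g(0)\|\leq4\pi d\eps\Lambda\|g\|_\infty$. The bound on $1-\psi$ gives $\|F_\alpha(x+v)-g(v)\|\leq2\pi d\eps\Lambda\|g\|_\infty$. By \eqref{nik}, the integrand in \eqref{freeze} is therefore at most
$$(20d\eps\Lambda)^p(4\eps)^d\int_{\R^d}\|F_\alpha(x+v)\|^p|\psi(\eps v)|^p\,dv.$$
Also $\|F_\alpha(x)\|\leq\|F(x,\cdot)\|_\infty$, so \eqref{sup} gives $\int\|F_\alpha\|^p\leq N^{d+1}\int\|F\|^p$. Hence \eqref{freeze} is at most
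$$(20d\eps\Lambda)^p(4b)^dN^{2d+2}\int_{\A_\Z^d}\|F\|^p,$$
and the factor in front of the integral is at most $1/L$ if $C$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Multiply each $F_j(x,y)$ by $\psi(\tau x)$, where $0<\tau\leq\eps$. The resulting functions lie in $L^p$ and are $(N,2\eps)$-band-limited. As $\tau\to0$, both norms in the theorem converge to their original values, by Fatou's lemma and the bound $|\psi|\leq1$. So it suffices to treat $(N,2\eps)$-band-limited functions in $L^p$.

Put $J\coloneqq\lceil2L^2\rceil$ and $G\coloneqq(F_j^{\otimes J})_{j\leq M}$. This function takes values in a Hilbert space and is $(N^J,2J\eps)$-band-limited. Since $M^{1/(2J)}\leq e^{1/(4L)}$, we have pointwise
$$\max_j\|F_j\|\leq\|G\|^{1/J}\leq e^{1/(4L)}\max_j\|F_j\|.$$
Apply Proposition \ref{small} to $G$, with exponent $p/J\leq1$ and with $L$ replaced by a large fixed power $L^C$. For $C_0$ large enough this gives
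$$\sum_n\|\Sample G(n)\|^{p/J}=(1+O(L^{-C}))\int\|G\|^{p/J}.$$
Now take $p^{\rm th}$ roots, using $1/p\leq L$.
\end{proof}

Let $\mathcal G$ be the space of Schwartz--Bruhat functions on $\A_\Z^d$ with spectrum in $\Omega_{N,\eps}$. For $1<s\leq\infty$, we say that $f\in\ell^s(\Z^d)$ and $F\in L^s(\A_\Z^d)$ \emph{match} if
$$\sum_nf(n)\Sample G(n)=\int FG\qquad\text{for all }G\in\mathcal G.$$
Informally, $f$ and $F$ have the same Fourier transform on the major arcs.

\begin{lemma}[Adelic models]\label{model}
Let $L\geq2$, $1<s\leq\infty$, $d,s',\log N\leq L$ and $\eps\leq\exp(-L^{C_0})$. Every $f\in\ell^s$ matches some $F$ with $\|F\|_s\leq e^{1/L}\|f\|_s$. Every $F\in L^s$ matches some $f$ with $\|f\|_s\leq e^{1/L}\|F\|_s$.
\end{lemma}

\begin{proof}
By Theorem \ref{main} with exponent $s'$, the functional $G\mapsto\sum_nf(n)\Sample G(n)$ has norm at most $e^{1/L}\|f\|_s$ on the subspace $\mathcal G$ of $L^{s'}$. By the Hahn--Banach theorem it is represented by some $F\in L^s$ obeying this bound. For the converse, the lower bound in Theorem \ref{main} shows that $\Sample G\mapsto\int FG$ is a well-defined functional on the subspace $\Sample\mathcal G$ of $\ell^{s'}$, of norm at most $e^{1/L}\|F\|_s$. Extend it in the same way.
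\end{proof}

\begin{proof}[Proof of Theorem \ref{transfer}]
Suppose that $f_i$ matches $F_i$ for each $i$. Fix $j$ and $z$, and consider the kernel $\check m_j(z-z_1,\dots,z-z_r)$. If we integrate or sum all the variables but $z_i$ against the corresponding $F_l$ or $f_l$, we are left with an element of $\mathcal G$ in the variable $z_i$. Exchanging $f_i$ for $F_i$ one index at a time, we find that
$$\Op^\Z_{m_j}(f_1,\dots,f_r)=\Sample\,\Op_{m_j}(F_1,\dots,F_r).$$
The functions $\Op_{m_j}(F_1,\dots,F_r)$ are $(N^r,r\eps)$-band-limited. We apply Theorem \ref{main} to them, and Lemma \ref{model} to the inputs, in both cases with $L^3$ in place of $L$. Starting from arbitrary $f_i$, this bounds the discrete operator norm by $e^{(r+1)/L^3}\leq e^{1/L}$ times the adelic one. Starting from arbitrary $F_i$ gives the reverse inequality.
\end{proof}

\section{The optimal major arc construction}\label{arc-sec}

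Let $\mathcal L$ be the operator on $L^2(\hat\Z^d)$ with symbol $\log q(\alpha)$. For $t>0$, take independent random integers $\mathbf v_\ell\geq0$, indexed by the primes, with $\P(\mathbf v_\ell\geq j)=\ell^{-jt}$. The frequencies $\alpha$ for which $q(\alpha)$ divides the formal product $\prod_\ell\ell^{\mathbf v_\ell}$ form a subgroup. Its indicator function is the symbol of convolution with a symmetric probability measure, and has expectation $q(\alpha)^{-t}$. Hence $e^{-t\mathcal L}$ is a symmetric Markov semigroup.

We can therefore use the theorem of Carbonaro and Dragi\v{c}evi\'c \cite{cd} on generators of symmetric contraction semigroups. It implies that if $\phi_p<\phi<\pi/2$, and $\Psi$ is bounded and holomorphic in the sector $|\arg z|<\phi$, then
\begin{equation}\label{calculus}
\|\Psi(\mathcal L)f\|_p\leq C_{p,\phi}\,\sup|\Psi|\,\|f\|_p
\end{equation}
for all $f\in L^p(\hat\Z^d)$ of mean zero.

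\begin{proof}[Proof of Theorem \ref{iw}(i)]
Constants may depend on $d,p,\kappa,\sigma$. The condition $\sigma>\sigma_0$ says that
\begin{equation}\label{beta}
2\sigma+\kappa(\beta-1)>\beta+1
\end{equation}
for $\beta=\pi/(2\phi_p)$. Fix $1<\beta<\pi/(2\phi_p)$ for which \eqref{beta} still holds, and fix $\phi$ with $\phi_p<\phi<\pi/(2\beta)$. Put $k\coloneqq\log N$ and $D\coloneqq k^\sigma$, so that $1\leq D\leq k$. For $\Re u>0$ define
$$\Theta(u)\coloneqq\frac1Z\int_u^\infty e^{-D(t+1/t)}\,\frac{dt}t,\qquad Z\coloneqq\int_0^\infty e^{-D(t+1/t)}\,\frac{dt}t\geq e^{-3D},$$
where the first integral is taken along the ray through $u$. This function is holomorphic, and is $O(e^{3D})$ for $|\arg u|\leq\beta\phi$. On the positive real axis it takes values in $[0,1]$, and
$$1-\Theta(1/u)=\Theta(u)\leq e^{3D-Du}\qquad\text{for }u\geq1.$$

Define $\lambda>0$ by $D(\lambda/k)^\beta=(d+3)k$. Put $w_0(1)\coloneqq1$, and $w_0(q)\coloneqq\Theta((\log q/\lambda)^\beta)$ for $q\geq2$. By \eqref{calculus}, the symbol $w_0(q(\alpha))$ defines an operator of norm $O(e^{3D})$ on $L^p(\hat\Z^d)$.

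For $q\leq N$ we have $1-w_0(q)\leq e^{3D}N^{-d-3}$. For $q>N'$ and $N$ large, \eqref{beta} gives
$$D\Big(\frac{\log q}\lambda\Big)^\beta=\frac{D^2(\log q)^{\beta}}{(d+3)k^{\beta+1}}\geq(d+3)\log q,$$
so that $w_0(q)\leq e^{3D}q^{-d-3}$. Let $w$ equal $1$ for $q\leq N$, equal $w_0$ for $N<q\leq N'$, and vanish for $q>N'$. At most $q^d$ frequencies have denominator $q$, and the projection onto a single frequency has norm one. So $w(q(\alpha))$ also defines an operator of norm $O(e^{3D})$.

By Fubini's theorem, the adelic symbol $m(\theta)w(q(\alpha))$ has $L^p$ operator norm $O(e^{3D})\|\Op_m\|$. The claim now follows from Theorem \ref{transfer}, with $r=M=1$, with $N'$ in place of $N$, and with $L=\log^\kappa N$.
\end{proof}

For the lower bound we show that any $\ell^p$ multiplier gives rise to a bounded holomorphic function on a sector of angle $\phi_p$. This is a discrete form of the fact that uniform spectral multipliers of the Ornstein--Uhlenbeck operator are holomorphic in that sector \cite{gmmst}.

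\begin{proof}[Proof of Theorem \ref{iw}(ii)]
Constants may depend on $p$. Let $\mathfrak m$ be the symbol and $B$ its $\ell^p$ operator norm, so that $B\geq\sup|\mathfrak m|\geq1$. Put $P\coloneqq(\log N')^5$ and $n\coloneqq\lceil(\log N')^4\rceil$. For large $N$ we can choose distinct primes $\ell_1,\dots,\ell_n\in[P,2P]$; let $Q$ be their product. By de Leeuw's restriction theorem \cite{deleeuw}, the symbol $a/Q\mapsto\mathfrak m(a/Q,0,\dots,0)$ defines an operator $T$ on $L^p(\Z/Q\Z)$ of norm at most $B$.

Put $\xi_i(y)\coloneqq\sqrt2\cos(2\pi y/\ell_i)$. These functions are independent, with mean zero and variance one. For $S\subseteq[n]$ put $\xi_S\coloneqq\prod_{i\in S}\xi_i$. All its frequencies have denominator exactly $\prod_{i\in S}\ell_i$. Hence $\int(T\xi_S)\xi_{S'}=0$ for $S\neq S'$, while $w_S\coloneqq\int(T\xi_S)\xi_S$ satisfies $|w_S|\leq B$. Put
$$k\coloneqq\Big\lfloor\frac{\log N}{\log2P}\Big\rfloor,\qquad K\coloneqq\Big\lceil\frac{\log N'}{\log P}\Big\rceil,$$
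and fix a constant $A\geq2$ with $eA\exp(-\frac12A\cos\phi_p)\leq1/e$.

We have $w_S=1$ for $|S|\leq k$. If $K<|S|\leq10AK$, then the frequencies of $\xi_S$ have denominator in $(N',(N')^{20A}]$. They are thus at distance at least $(N')^{-20A-1}$ from $\Sigma_{N'}$. Taking $C_p\coloneqq20A+2$, we conclude that $w_S=0$ for such $S$.

Consider the holomorphic function
$$\Phi(\zeta)\coloneqq(1+\zeta/n)^{-n}\sum_Sw_S(\zeta/n)^{|S|}$$
on the region $\mathcal D\coloneqq\{r_0\leq|\zeta|\leq r_1,\ |\arg\zeta|\leq\phi_p\}$, where $r_0\coloneqq k/10$ and $r_1\coloneqq AK$. We claim that $\Phi=O(B)$ on $\mathcal D$.

For small real $a,b$ put $u\coloneqq a+ib$ and $u'\coloneqq(p-1)a-ib$, so that
$$uu'=(p-1)a^2+b^2+i(p-2)ab.$$
The argument of $uu'$ ranges over $[-\phi_p,\phi_p]$, since $\tan\phi_p=|p-2|/(2\sqrt{p-1})$. So for $\zeta\in\mathcal D$ we can arrange that $uu'=\zeta/n$, with $|u|^2=O(|\zeta|/n)$. By Taylor expansion, both $\log\|1+u\xi_i\|_p$ and $\log\|1+u'\xi_i\|_{p'}$ equal $\frac12((p-1)a^2+b^2)+O(|u|^3)$. Hence
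$$\|1+u\xi_i\|_p\,\|1+u'\xi_i\|_{p'}=|1+\zeta/n|\,e^{O(|u|^3)}.$$
Put $f\coloneqq\prod_i(1+u\xi_i)$ and $g\coloneqq\prod_i(1+u'\xi_i)$. Then $\int(Tf)g=(1+\zeta/n)^n\Phi(\zeta)$. Since $n|u|^3=O(r_1^{3/2}n^{-1/2})=O(1)$, the claim follows from H\"older's inequality.

Next we estimate $\Phi$ on the two circular arcs of $\partial\mathcal D$, using $\binom njn^{-j}\leq1/j!$. On the inner arc,
$$|\Phi-1|\leq2B\sum_{j>k}\frac{r_0^j}{j!}\leq2Be^{-k}.$$
On the outer arc we have $|1+\zeta/n|^n\geq\exp(\frac12r_1\cos\phi_p)$, and $\sum_{j\leq K}r_1^j/j!\leq(eA)^K$. By the choice of $A$,
$$|\Phi|\leq Be^{-\frac12r_1\cos\phi_p}\Big((eA)^K+\sum_{j>10AK}\frac{r_1^j}{j!}\Big)\leq2Be^{-K}.$$

Put $\beta\coloneqq\pi/(2\phi_p)$, so that $\kappa_p=\frac{\beta+1}{\beta-1}$. The harmonic function
$$h_0(\zeta)\coloneqq\Re\big((r_0/\zeta)^\beta-(r_0\zeta/r_1^2)^\beta\big)$$
is at most $1$ on the inner arc and vanishes on the rest of $\partial\mathcal D$. The function $h_1(\zeta)\coloneqq h_0(r_0r_1/\zeta)$ has the same property for the outer arc. By the maximum principle,
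$$|\Phi-1|\leq O(B)e^{-kh_0},\qquad|\Phi|\leq O(B)e^{-Kh_1}\qquad\text{on }\mathcal D.$$
For real $\lambda\in[k,K]$ we have $h_0(\lambda)\geq c(k/\lambda)^\beta$ and $h_1(\lambda)\geq c(\lambda/K)^\beta$. Choose $\lambda\coloneqq(k^{\beta+1}K^{\beta-1})^{1/(2\beta)}$. Then
$$1\leq|\Phi(\lambda)-1|+|\Phi(\lambda)|\leq O(B)\exp\big(-c\,(k^{\beta+1}/K^{\beta-1})^{1/2}\big).$$
Up to constants depending on $\kappa$, we have $k\asymp\log N/\log\log N$ and $K\asymp\log^\kappa N/\log\log N$. Since $\frac12(\beta+1-\kappa(\beta-1))=\sigma_0$, the lower bound on $B$ follows.
\end{proof}

\appendix

\section{A lower bound for the width}\label{width-sec}

We prove Proposition \ref{width}. The idea is that a sum of fractional parts can stay close to a lattice throughout a long interval, although it is spread out on $\hat\Z$. Constants may depend on $p$ and $\beta$.

Let $h$ be the least even integer exceeding $\log^\beta N+1$. Put $P\coloneqq h^{10/p}$ and $k\coloneqq\lfloor\log N/\log2P\rfloor$. Choose distinct primes $\ell_{ij}\in[P,2P]$ for $i\leq k$ and $j\leq h$, and put $Q_i\coloneqq\prod_j\ell_{ij}$. Write $1/Q_i=\sum_ja_{ij}/\ell_{ij}\bmod1$, where $a_{ij}$ is coprime to $\ell_{ij}$. Define
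$$S_i(y)\coloneqq\sum_{j\leq h}\Big(\Big\{\frac{a_{ij}y}{\ell_{ij}}\Big\}-\frac12\Big),\qquad G\coloneqq\prod_{i\leq k}S_i,$$
where $\{\cdot\}$ is the fractional part. Then $G$ has spectrum in $\Sigma_N$, and $S_i(y)=y/Q_i\bmod1$. The $S_i$ are independent under Haar measure. Each can be coupled, to within $h/P$, with a sum $\mathbf S$ of $h$ independent uniform variables on $[-\frac12,\frac12]$.

The function $\rho(\xi)\coloneqq\E\cos2\pi\xi\mathbf S=(\frac{\sin\pi\xi}{\pi\xi})^h$ is non-negative and vanishes at $\xi=1$. It is at least $c$ for $|\xi|\leq h^{-1/2}$. From the identity $|x|^p=c_p\int_\R(1-\cos2\pi x\xi)|\xi|^{-1-p}\,d\xi$, with $c_p>0$, we obtain
$$\E|\mathbf S|^p\cos2\pi\mathbf S=-c_p\int_\R\frac{\rho(1-\xi)}{|\xi|^{1+p}}\,d\xi\leq-ch^{-1/2}.$$
Also $\E|\mathbf S|^p\leq h^{p/2}$. If $0\leq n\leq1/\eps$, then $n/Q_i\leq1/P$. Replacing $\mathbf S$ by $S_i$, and shifting the phase by $n/Q_i$, therefore causes errors of size $O(h^{-8})$. For large $N$ we conclude that
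$$\int_{\hat\Z}|S_i|^p\big(1-\cos2\pi(S_i-n/Q_i)\big)\geq\big(1+ch^{-(1+p)/2}\big)\int_{\hat\Z}|S_i|^p.$$

The function $\omega(y)\coloneqq\prod_i(1-\cos(2\pi y/Q_i))$ is a probability density on $\hat\Z$. By independence, for every such $n$,
$$\int_{\hat\Z}\omega(y)|G(y+n)|^p\,dy\geq\Gamma\int_{\hat\Z}|G|^p,\qquad\text{where }\Gamma\coloneqq\big(1+ch^{-(1+p)/2}\big)^k.$$
Average over $0\leq n\leq1/(2\pi\eps)$. Since $G$ is periodic, there is an integer $t$ for which the average of $|G(t+n)|^p$ over these $n$ is at least $\Gamma\int|G|^p$.

Finally put $F(x,y)\coloneqq\psi(\eps(x-t))G(y)$, with $\psi$ as in \eqref{psi}. This function is $(N,\eps)$-band-limited, and $\psi(\eps n)\geq1/2$ for the above $n$. Hence $\|\Sample F\|_{\ell^p}^p\geq c\,\Gamma\,\|F\|_{L^p}^p$. Since
$$\log\Gamma\geq c\,\frac{(\log N)^{1-\beta(1+p)/2}}{\log\log N}$$
and $\beta(1+p)<2$, the proposition follows. \qed

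\end{document}
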